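\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Fp}{{\bf F}_p}
\newcommand{\val}{\operatorname{val}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Norm}{\operatorname{Norm}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\uu}{\langle u\rangle}

\begin{document}

\title{A generic four-manifold that has a pseudo-rotation is toric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a Delzant polygon from the Floer cohomology of the iterates of a
Hamiltonian pseudo-rotation of a rational surface with generic symplectic class.
It follows that a simply connected symplectic four-manifold with generic class
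has a pseudo-rotation if and only if it is toric. In particular, on a non-toric
rational surface with generic class, every strongly nondegenerate Hamiltonian
diffeomorphism has infinitely many periodic points.
\end{abstract}

\section{The result}

In \cite{HK} a limit of toric symplectic forms is shown to have no periodic
Hamiltonian. One step is Karshon's theorem \cite{Ka} that in dimension four a
Hamiltonian circle action with isolated fixed points is part of a toric action.
One may ask whether periodicity is needed for such a conclusion.

Call a Hamiltonian diffeomorphism {\em strongly nondegenerate} if the fixed
points of all its iterates are nondegenerate. Call it a {\em pseudo-rotation} if
in addition the number of its periodic points is the sum of the Betti numbers. A
generic element of a toric action is one, and there are others with very
different dynamics \cite{AK,LRS}. As far as we know, all examples live on
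manifolds having a Hamiltonian circle action with isolated fixed points.

Call $[\omega]$ {\em generic} if it vanishes on no nonzero integral homology
class; this excludes countably many hyperplanes. We prove in Theorem \ref{main}
that {\em a closed simply connected symplectic four-manifold with generic class
has a pseudo-rotation exactly if it is toric}. The strongly nondegenerate Conley
conjecture for the non-toric generic rational surfaces follows. These include,
for example, all those with $c_1\cdot[\omega]\le0$.

Earlier obstructions to pseudo-rotations come from a lack of holomorphic spheres
\cite{GG1,CGG1,CGG2,Sh2,BSWX}. Among them is the exclusion of the monotone cubic
surface in \cite{SW}. For rational surfaces the Gromov--Witten invariants do not
depend on $[\omega]$, whereas being toric does, so something finer is needed.

In what follows we show that the iterates of a pseudo-rotation approach the
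identity in a Floer-theoretic sense, as was proved for $CP^n$ in \cite{GG2}. We
then use Steenrod operations at all primes, in a way reminiscent of the
Higgs--de Rham flow \cite{LSZ}, to recover the data of a circle action. Playing
these operations against the action filtration is an idea of
\cite{Sh1,Sh2,CGG2}. We do not treat degenerate maps or non-generic classes, and
so we prove nothing about the regular pentagon space itself.

\section{Quantum cohomology and pseudo-rotations}

Until Theorem \ref{main}, $M$ is $CP^2$ blown up at $n\ge4$ points, with a
generic class. We put $\chi=n+3$, identify $\Gamma=H_2(M;\Z)$ with $H^2(M;\Z)$,
and divide all degrees by two.

\subsection{Valuations.}
Let $\Lambda$ be the Novikov ring of $\Gamma$ over $\Z$, with
$\val q^A=\omega(A)$ and $\deg q^A=c_1(A)$. By genericity every nonzero element
has a single leading monomial, and the versions $\Lambda_p$ over $\Fp$ and
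$\Lambda_0$ over $\Q$ are fields. Let $V$ and $V_p$ be the quantum cohomology
rings. Fix $\delta>0$ below the areas of all $J$-spheres for some $J$, so that
all quantum corrections below have valuation at least $\delta$.

A {\em valuation} on $V_p$ is a function $\nu$ having a homogeneous {\em
orthogonal} basis, meaning that
$\nu(\sum f_ib_i)=\min(\val f_i+\nu(b_i))$. It extends to exterior powers. The
standard valuation $\nu_0$ has a basis of $H^*(M)$ as orthogonal basis, with
values $0$. We write $\vol$ for the wedge of that basis. ``Higher'' means of
strictly larger valuation.

\begin{Lemma}\label{qh}
Each $V_p$, and $V_0$, is a product of fields. For $p=2$ or $p=3$ there are
$h\in\Gamma$, $A\in\Gamma\setminus p\Gamma$ and a factor of $V_p$ in which
$\val(h^p-q^A)>\omega(A)$.
\end{Lemma}

\begin{proof}
We use the degeneration of \cite{Ba}. An exceptional class $E$ has
Gromov--Witten invariant $1$. Any other class $A$ with nonzero invariant has
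$A\cdot E\ge0$, and if $A\cdot E=0$ its invariant is that of the blow-down
\cite{GP}.

Let $M'$ be the blow-down of disjoint exceptional classes $E_i$. Let
$\eta=\kappa F+\sum\epsilon_iE_i$ with $\epsilon_i>0$, where either $\kappa=0$,
or $\kappa>0$ and $F$ is the fibre of a ruling of $M'$. Use a basis of $H^*(M')$
together with the $q^{-E_i}E_i$. By the divisor axiom, a term $q^AE_i$ with
$A\ne E_i$ occurs in a product only if $A\cdot E_i\ge1$. So the structure
constants involve only monomials with $\eta\ge0$. Discard those with $\eta>0$.
Then the $q^{-E_i}E_i$ become orthogonal idempotents, and the remaining factor
is the quantum ring of $M'$ with only the classes $\eta\cdot A=0$ retained.

Taking $\eta=E$, we see that the discriminant of $V_p$ is nonzero if it is
nonzero for $M'$. For the one-point blow-up, the fibre class is a generator with
$F^4+q^EF^3=q^{2E+F}$. The discriminant is then a monomial times
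$256q^F+27q^{2E}$, which is nonzero in every characteristic.

Now take a reduced basis $L,E_1,\dots,E_n$ \cite{LL,KK}, with areas scaled to be
$1,\delta_1>\dots>\delta_n$ and $\delta_1+\delta_2+\delta_3<1$. If
$\delta_1<1/3$, put $\lambda=1/3$. Then $\eta=\omega-\lambda c_1$ has the above
form with $M'=CP^2$, where $L^3=q^L$. If $\delta_1>1/3$, put $F=L-E_1$ and
$\lambda=\omega(F)/2$, and blow down the smaller of $E_i$ and $F-E_i$ for each
$i\ge2$. Again $\eta=\omega-\lambda c_1$ has the above form, now with
$\kappa>0$. If $h\cdot F=1$, then $h^2$ acts as $q^F$ on the span of $F$ and
$\pt$ in the truncated ring. In both cases, rescale classes of degree $j$ by a
scalar of valuation $-j\lambda$. This makes the structure constants integral
with the truncated ring as reduction, and the eigenvalue just found lifts.
\end{proof}

\subsection{Steenrod operations.}
Fix a prime $p$. Let $V_p\uu$ and $V_p\langle u^{\pm1}\rangle$ consist of the
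series in a variable $u$ of degree $1$ whose coefficients tend to zero. For
$D\in\Gamma$ let $\nabla_D=u\partial_D+D$, where $\partial_Dq^A=(D\cdot A)q^A$.
By \cite{SW}, each $z\in V_p$ gives a $\Lambda_p\uu$-linear operator $\Sigma_z$
on $V_p\uu$ commuting with every $\nabla_D$. It is additive in $z$, and
$$\Sigma_{zz'}=\Sigma_z\Sigma_{z'},\qquad \Sigma_{fz}=f^p\Sigma_z\ \ (f\in\Lambda_p),
\qquad \Sigma_z\equiv z^p \pmod u .$$
The quantum Steenrod power $P(z)=\Sigma_z(1)$ multiplies degrees by $p$. Up to
quantum corrections,
$$P(1)=1,\qquad P(D)=D^p-u^{p-1}D,\qquad P(\pt)=u^{2(p-1)}\pt .$$
So $\det P$ has leading term $\pm u^{(p-1)\chi}$, and $P$ takes a basis of $V_p$
to a basis of $V_p\langle u^{\pm1}\rangle$.

Given $\nu$ with orthogonal basis $b_i$, let $\tilde\nu$ be the valuation for
which the $u^jP(b_i)$ are orthogonal with values $p\nu(b_i)$. Let $\Phi\nu(z)$
be the largest value of $\tilde\nu$ on an element of $V_p\uu$ that reduces to
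$z$ modulo $u$.

\begin{Lemma}\label{flow}
$V_p\uu$ has a homogeneous basis orthogonal for $\tilde\nu$. Its reduction is
orthogonal for $\Phi\nu$, with the same values, and these are the $p\nu(b_i)$
modulo $\omega(\Gamma)$. If the $\nu(b_i)$ vary linearly with a parameter
$\epsilon$, one basis serves for all small $\epsilon\ge0$. Moreover
$\Phi\nu(\vol)=p\nu(\vol)$, the map $\Phi$ multiplies uniform distances by at
most $p$, and $\Phi(\nu(a\,\cdot))=(\Phi\nu)(a^p\,\cdot)$ for a unit $a$.
\end{Lemma}

\begin{proof}
The $\Lambda_p\uu$-span of the $P(b_i)$ has codimension $(p-1)\chi$ in $V_p\uu$.
It has a complement made of combinations of the $u^{-j}P(b_i)$ with $j>0$, and
Gaussian elimination gives that complement an orthogonal basis. So the leading
terms of $V_p\uu$ form a graded $\Fp[\Gamma][u]$-module containing the span of
the $P(b_i)$ with the same codimension. This module is free. Choose a
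homogeneous basis of it, triangular for the ordering of the $b_i$ by the slope
of $\nu(b_i)$, and lift it. The lifts are orthogonal, and they form a basis
because their determinant has a leading term free of $u$. Higher terms stay
higher for small $\epsilon$. The last sentence follows from the form of $\det P$
and from the properties of $\Sigma_a$.
\end{proof}

We say that orthogonal bases $b_i$ for $\nu$ and $b_i'$ for $\Phi\nu$ are {\em
matched}, with exponents $m_i$, if
$$P(b_i)=c_iu^{m_i}\tilde b_i+\text{higher},\qquad c_i\in\Fp^\times,$$
for an orthogonal basis $\tilde b_i$ lifting $b'_i$. In that case
$\sum m_i=(p-1)\chi$.

\subsection{Pseudo-rotations.}
Let $\varphi$ be a pseudo-rotation of $M$. Passing to an iterate, we assume its
$\chi$ periodic points are fixed. By the Lefschetz formula each has index $+1$
for every iterate, so the Floer differentials vanish. For the same reason each
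is either elliptic, with irrational rotation angles $\beta_x,\beta_x'$, or has no
eigenvalue on the unit circle. For $k\neq0$ put
$$\age_x(k)=\{k\beta_x\}+\{k\beta'_x\}$$
in the first case, where braces denote fractional parts, and $\age_x(k)=1$ in the
second.

Cap the orbits and let $\mathcal A_x$ be their actions. The PSS map turns the
iterated orbits into a homogeneous $\Lambda$-basis $x^k$ of $V$, and
$\deg x^k-\age_x(k)$ is linear in $k$. In each characteristic let $\nu_k$ be the
valuation for which this basis is orthogonal with values $k\mathcal A_x$. We use
the following facts.

\begin{enumerate}
\item[(F1)] For all $k,l\in\Z$ one has $\nu_{k+l}(zz')\ge\nu_k(z)+\nu_l(z')$.
The bases $x^k$ and $x^{-k}$ are Poincar\'e dual up to sign \cite{MS,EP}.
\item[(F2)] If $\age_x(k)+\age_x(l)=\age_x(k+l)$, then
$x^kx^l=\pm x^{k+l}+\text{higher}$, because the constant pair of pants is
regular \cite{CGG1}. (Duality reduces to the case where $k$ and $l$ have the
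same sign.)
\item[(F3)] If $k\ne0$, $z\neq0$ and $\alpha\in H^{>0}(M)$, then
$\nu_k(\alpha z)>\nu_k(z)$, since a cycle dual to $\alpha$ can avoid the fixed
points.
\item[(F4)] In characteristic $p$ one has $\Phi\nu_k=\nu_{pk}$. The bases $x^k$
and $x^{pk}$ are matched, with exponents $p\,\age_x(k)-\age_x(pk)$. This is the
leading term of the equivariant pair-of-pants product \cite{Se,SZ}, together
with its identification with $P$; see \cite{CGG2,BSWX}.
\end{enumerate}

Let $G$ be the closure, in a torus, of the multiples of the vector of all the
angles. Passing to a further iterate, we assume $G$ connected. If the $k$-th
multiple is near the identity, write $\bar k$ for its logarithm in the Lie
algebra $\mathfrak g$. The angles give nonzero linear forms $w_x,w'_x$ on
$\mathfrak g$, the {\em weights}. Fix an open cone $\mathcal C\subset\mathfrak g$
on which no weight vanishes. The {\em index} of $x$ is its number of negative
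weights on $\mathcal C$, or $1$ if $x$ is not elliptic.

\section{Iterates close to the identity}

\subsection{A minimum and a maximum.}

\begin{Lemma}
There are fixed points $x_0$ of index $0$ and $x_\infty$ of index $2$.
\end{Lemma}

\begin{proof}
For small $\bar k\in\mathcal C$ the exponents in (F4) are $p-1$ times the
indices. So the indices have average $1$, and it suffices to show that they are
not all $1$. Suppose they are. Take $p,h,A$ from Lemma \ref{qh}, let $e$ be the
idempotent of the factor given there, and put $y=(h^p-q^A)e$. Write
$\|z\|_k=\min_{z'}(\nu_k(zz')-\nu_k(z'))$.

Since all exponents are equal, the leading part of an operator
$\sum f_i\Sigma_{z_i}$ in the basis of lifted orbits does not involve $u$. It
therefore survives modulo $u$. In the basis $P(x^k)$, the matrices of
$\Sigma_{he}$ and $q^A\Sigma_e$ have no monomial in common, because
$A\notin p\Gamma$. As $\|e\|_k\le0$, we get $\|y\|_{pk}\le\omega(A)$. In the same
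way $\|y^{p^r}\|_{p^{r+1}k}\le p^r\omega(A)$ for any given $r$, once $\bar k$ is
small enough. But by (F1) the left side is at least
$\nu_0(y^{p^r})=p^r\val y+O(1)$, and $\val y>\omega(A)$.
\end{proof}

Normalize the Hamiltonian so that $\mathcal A_{x_0}=0$, and put $a_k=x_0^k$. We
write $z_0$ for the $H^0$-component of $z\in V$.

\begin{Lemma}\label{unit}
If $\age_{x_0}(k)$ is small, then $a_k$ is a unit of $V$. There is a number
$d(k)$, tending to $0$ with this age, such that in every characteristic
\begin{equation}\label{near}
0\le\nu_{k+l}(a_kz)-\nu_l(z)\le d(k)\qquad(l\in\Z,\ z\ne0).
\end{equation}
\end{Lemma}

\begin{proof}
Write $a=a_k$ and $d(k)=\val\Norm(a)+\nu_k(\vol)$. By (F1), multiplication by
$a$ does not decrease values from $\nu_0$ to $\nu_k$, and $d(k)$ is the total
increase. Hence $\nu_k(az)\le\nu_0(z)+d(k)$. By duality
$\nu_{-k}(a^{-1})\ge-d(k)$, which gives \eqref{near}. We first show that
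$d(k)\to0$ in characteristic $2$.

{\em Step 1.} Write $V_2=\prod K_i$ as a product of fields, with units $e_i$. By
(F1), $\nu_k(e_i)$ is superadditive in $k$. Also
$\nu_k(z)=\val z+\nu_k(e_i)+O(1)$ on $K_i$, and duality bounds
$\nu_k(e_i)+\nu_{-k}(e_i)$. So, as in \cite{EP}, there are reals $\mu_i$ with
\begin{equation}\label{qm}
\nu_k\Big(\sum z_i\Big)=\min_i(\val z_i+k\mu_i)+O(1)
\end{equation}
uniformly in $k$ and $z_i\in K_i$.

Let $I$ be a sum of factors, with idempotent $e$, complement $I'$ and a fixed
volume element. Put $\mu_I=\sum_{K_i\subset I}\mu_i\dim K_i$. Let $s_k\le s_k'$
be the values of the volume element under the restriction of $\nu_k$ and under
the quotient valuation on $V_2/I'$. We claim that for some $\gamma$,
\begin{equation}\label{deg}
s_k\le\gamma+k\mu_I\le s'_k\qquad(k\ne0).
\end{equation}
The image of the projector $\Sigma_e$ is a free module reducing to $I$. Lift the
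volume element to a generator of its top exterior power. Then $P$ takes the
volume element to a multiple $g(u)$ of this lift; put $\gamma=\val g$. Reduction
modulo $u$ does not decrease valuations, so $s_{2k}\ge2s_k-\gamma$. Since
$s_k-k\mu_I$ is bounded, the first inequality follows. For the second, apply the
first to $I'$. The two constants $\gamma$ add up to $\val\det P=0$, and
$\nu_k(\vol)=k(\mu_I+\mu_{I'})$ by \eqref{qm} and Lemma \ref{flow}.

{\em Step 2.} Take a sequence of $k$ with ages tending to $0$, and put
$t_i=\val(ae_i)+k\mu_i$. For each fixed $J$, (F2) eventually gives
$\nu_{Jk}(a^J)=0$, so $\min t_i\to0$ by \eqref{qm}. Pass to a subsequence along
which each $t_i$ converges in $[0,\infty]$, and let $I$ be the sum of the factors
with $t_i\to0$.

For a large fixed $J$, \eqref{qm} gives $\nu_{Jk}((1-e)a^J)\ge0$, and so
$\nu_{Jk}(ea^J)\ge0$. Thus $ea^J$ maps the quotient valuation at time $l$ to the
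restricted one at time $l+Jk$ without decrease. Taking determinants,
$$s_{l+Jk}\ge s'_l+Jk\mu_I-o(1).$$
With $l=-Jk$ and $l=0$, \eqref{deg} gives $s_0\ge\gamma\ge s'_0$. So the two
valuations on $I$ at time $0$ agree, and $\nu_0(e)\ge0$. As $H^*(M)$ has no
idempotents other than $0$ and $1$, we get $e=1$. Therefore
$d(k)=\sum t_i\dim K_i\to0$. The value of $d(k)$ in characteristic $0$ is no
larger.

{\em Step 3.} In any characteristic in which $d=d(k)$ is small,
\begin{equation}\label{zero}
\nu_k(az)\le\val z_0 .
\end{equation}
Otherwise there is a $z$ with $z_0=1$ and $\nu_k(az)>0$. Then
$\nu_0((1-z)^3)\ge\delta-3d>0$, and the identity $1=3z-3z^2+z^3+(1-z)^3$ gives
$\nu_{3k}(a^3)>0$, against (F2). It now follows from (F2) that
\begin{equation}\label{mult}
a_ka_l=\pm a_{k+l}(1+z),\qquad \val z_0>0,\quad \nu_0(z)>-d(k+l),
\end{equation}
and $\Norm(1+z)$ has leading term $1$.

So the leading coefficient of $\Norm(a_k)\in\Lambda$ is multiplicative in $k$ up
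to sign. Its order $o(k)\ge0$ at a given prime is therefore additive. If both
fractional parts in $\age_{x_0}(l)$ are less than $1/N$ times those for $k$, then
$o(k)\ge No(l)$. For $N>o(k)$ this forces $o(l)=0$, and $k$ is a sum of such $l$.
Hence the leading coefficient is $\pm1$. So $a_k$ is a unit, and $d(k)$ is the
same in all characteristics.
\end{proof}

By \eqref{mult} and Lemma \ref{flow}, $d(jk)=jd(k)$ as long as the ages remain
small.

\subsection{Constant valuations.}
Call a valuation {\em constant} if it has an orthogonal basis in $H^*(M)$.

\begin{Lemma}\label{flag}
For $\xi$ in some nonempty open subcone of $\mathcal C$ there are $\chi$ numbers
$H_i$ with the following property. For every prime $p$ there is a homogeneous
basis $\alpha_i$ of $H^*(M;\Fp)$ such that, for small $t>0$ and
$\bar k\to t\xi/p$, the valuations $\nu_{pk}(a_k^p\,\cdot)$ are constant and
converge uniformly to the valuation $N_t$ for which the $\alpha_i$ are
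orthogonal with values $tH_i$. The number attached to $1$ is $0$, and those
attached to $H^2$ lie strictly between $0$ and the one attached to $\pt$. The
range of $t$ does not depend on $p$.
\end{Lemma}

\begin{proof}
For small $\bar k\in\mathcal C$ put $\rho_k=\nu_k(a_k\,\cdot)$. Let $\gr\rho_k$
be the valuation it induces on the quotients of the filtration of $V$ by the
$H^{\ge j}(M)\otimes\Lambda$. This is unchanged if $a_k$ is multiplied by a
factor $1+z$ as in \eqref{mult}. So $\gr\rho_{k+l}$ is within $d(l)$ of
$\gr\rho_k$, and $\gr\rho_k$ is uniformly continuous in $\bar k$ on compact
subsets of $\mathcal C$.

{\em There is a $\Lambda$-basis $1,y_i,\pt$, with $y_i\in H^{>0}\otimes\Lambda$,
that is orthogonal for $\rho_k$ in all characteristics.} Start from the basis
$x^k/a_k$, which contains $1$. By \eqref{zero} we may remove the
$H^0$-components of its other members. Next, Lemma \ref{unit} and \eqref{zero}
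apply also to $a'=x_\infty^{-k}$. The $x_\infty^k$-coordinate of $a_k\pt$ is
$\pm f$, where $f=(a_ka')_0$. This coordinate is a leading one, by duality and
\eqref{zero} for $a'$. Since $\Norm(a_ka')$ is a unit with the same leading term
as $f^\chi$, $f$ is a unit. So we may exchange this member of the basis for
$\pt$.

Now work in characteristic $p$, with $p\bar k$ still small. Write
$y_i=D_i+f_i\pt$ with $D_i\in H^2\otimes\Lambda$, and let $D_i^{(p)}$ be obtained
by raising coordinates to the $p$-th power. Up to higher terms, $P$ takes
$1,y_i,\pt$ to
$$1,\qquad -u^{p-1}(D_i^{(p)}-u^{p-1}f_i^p\pt),\qquad u^{2(p-1)}\pt .$$
Indeed the quantum corrections are higher because $pd(k)$ is much smaller than
$\delta$. For $p=2$ the classical square is the cup product with $c_1$, which is
higher by (F3). Hence $\Phi\rho_k=\nu_{pk}(a_k^p\,\cdot)$ has the orthogonal
basis $1,D_i^{(p)},\pt$. In other words, it equals $\gr\rho_{pk}$ and is the
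Frobenius twist of $\gr\rho_k$.

Any small $\bar k\in\mathcal C$ can be approximated by points $p^r\bar l$, for
each $r$. So $\gr\rho_k$ is a limit of $r$-fold Frobenius twists. For such a
twist, the decomposition of $\sum q^A\alpha_A$ according to $A$ modulo
$p^r\Gamma$ is orthogonal. Letting $r\to\infty$, we find that $\gr\rho_k$ is
constant. This holds for all $p$, hence also in characteristic $0$.

Choose a $\Z$-basis of $H^*(M)$ that is orthogonal for $\gr\rho_k$ in
characteristic $0$. Its transition matrix to $1,D_i,\pt$ lies in $GL(\Lambda)$
and preserves values. So the leading part of this matrix is invertible over
$\Z$, and the basis is orthogonal, with the same values, in every
characteristic. The list of these values is thus independent of $p$, and is
multiplied by $p$ when $k$ is.

Consequently the values extend to a continuous function of $\bar k$ that is
homogeneous of degree one. Let $(H_i)$ be its value at $\xi$. The strict
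inequalities hold at each $\bar k$ by (F3), and therefore on an open subcone.
Finally, $H^*(M;\Fp)$ has only finitely many flags, so by continuity the flag
does not change along the ray through $\xi$.
\end{proof}

\section{The data of a circle action}

Fix a rational $\xi$ as in Lemma \ref{flag}, scaled so that the weights of $x_0$
on it are coprime integers. From now on ``weights'' are the rational numbers
$w_x(\xi),w'_x(\xi)$. If these have sum zero, or if $x$ is not elliptic, we
redefine them to be $1,-1$. Put
$$f_x(t)=\{w_xt\}+\{w'_xt\},\qquad h_x=w_x+w'_x .$$

\subsection{A periodic family of valuations.}
In characteristic $p$, extend $N_t$ to all $t>0$ by $N_{pt}=\Phi N_t$. For large
$r$ it is the limit of $\nu_{p^rk}(a_k^{p^r}\,\cdot)$ as $\bar k\to t\xi/p^r$.
So, with $N_0=\nu_0$,
$$N_{t+t'}(zz')\ge N_t(z)+N_{t'}(z'),\qquad N_t(\vol)=t\sum H_i .$$
Let $W(t,\theta)=\{N_t\ge\theta\}/\{N_t>\theta\}$. It is a graded module over
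$H^*(M;\Fp)$, and its dimension is the number of $i$ with
$tH_i\in\theta+\omega(\Gamma)$.

\begin{Lemma}\label{period}
There is a homogeneous unit $S$ with $N_{t+1}(Sz)=N_t(z)$ for all $t\ge0$. In
particular $H_i=\omega(v_i)$ for unique classes $v_i\in\Gamma$, which do not
depend on $p$.
\end{Lemma}

\begin{proof}
Approach $\xi/p^r$ so that $\age_{x_0}(p^rk)\to0$. By \eqref{near},
multiplication by $\pt$ raises the value of $a_{p^rk}$ by at most $d(p^rk)$,
which tends to $0$. So it preserves the $N_1$-value of some member $S$ of an
orthogonal basis. Every nonzero ideal of $H^*(M;\Fp)$ contains $\pt$, so the
leading term of $S$ generates a free module, of dimension $\chi$. Thus
$N_1(S\,\cdot)-\nu_0$ is a constant function. The smallest $H_i$ is $0$, so after
multiplying $S$ by a monomial this constant is $0$. For general $t$ we have the
inequality $N_{t+1}(Sz)\ge N_t(z)$, and the determinants agree.
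\end{proof}

Let $\mathcal T$ be the space of leading terms of $\tilde N_t$ at the value
$p\theta$. Let $\mathcal L\subset\mathcal T$ be the $\Fp[u]$-lattice of leading
terms of $V_p\uu$. Then
$$\mathcal T=\bigoplus_{A\in\Gamma/p\Gamma}q^AP\big(W(t,\theta-\omega(A)/p)\big)[u^{\pm1}],
\qquad \mathcal L/u\mathcal L=W(pt,p\theta).$$
We have $\nabla_DP(z)=\Sigma_z(D)$. Expressing $D$ in terms of $P(D)$, we find
that $\nabla_D/u$ acts on the summand indexed by $A$ as
\begin{equation}\label{conn}
D\cdot A-u^{-p}D\qquad(\text{plus }u^{-4}D^2\text{ if }p=2),
\end{equation}
where $D$ acts through the module structure of $W$. The operator $\nabla_D$
preserves $\mathcal L$ and acts on $\mathcal L/u\mathcal L$ as $D$.

If $W(pt,p\theta)$ is a cyclic module, then $\mathcal T$ is cyclic under these
operators, and so is each summand, since the summands are the generalized
eigenspaces. Starting from Lemma \ref{period}, we conclude that {\em in
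characteristic $p$ every $W(p^{-r},\theta)$ is cyclic}.

Take $t=1/p$ and $\theta=0$. Here $\mathcal L/u\mathcal L$ is free of rank one
over $H^*(M;\Fp)$. Setting $u=1$ identifies $\mathcal T$ with the algebra
$\mathcal H_p$ generated by the operators \eqref{conn}. It has a basis consisting
of $1$, a basis of $H^2$, and one product of two classes with intersection
number $1$. By homogeneity, the last coordinate $\lambda$ satisfies
\begin{equation}\label{trace}
\lambda(1)=\lambda(D)=0,\qquad \lambda(DD')=D\cdot D'.
\end{equation}
In particular the pairing $\lambda(zz')$ is nondegenerate.

\begin{Lemma}\label{points}
The $v_i$ are distinct. There are nonzero integers $e_v$, indexed by them, such
that $\sum1/e_v=0$ and $\sum_v g(v)g'(v)/e_v=D\cdot D'$ for all affine functions
$g,g'$ with linear parts $D,D'$. Exactly two of the $e_v$ are positive. For
distinct points $v,v',v'',v'''$,
\begin{equation}\label{ortho}
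(v-v')^2=e_v+e_{v'},\quad (v-v')\cdot(v-v'')=e_v,\quad (v-v')\cdot(v''-v''')=0 .
\end{equation}
\end{Lemma}

\begin{proof}
For large $p$ the strict inequalities of Lemma \ref{flag} show that $H^{>0}$
acts trivially on each $W(1/p,\theta)$. Being cyclic, these spaces have dimension
at most $1$. So the $v_i$ are distinct, and $\mathcal H_p=\Fp^\chi$ with $D$
acting by $-D\cdot v_i$. Thus \eqref{trace} is a linear system for coefficients
$\lambda_v$ that is solvable modulo all large primes, hence over $\Q$.

The points $v$ affinely span $\Gamma\otimes\Q$, which has dimension $\chi-2$, and
so do those with $\lambda_v\ne0$. As the latter satisfy an affine relation, no
$\lambda_v$ vanishes. Put $e_v=1/\lambda_v$. For the form $\sum\lambda_vg(v)g'(v)$
on $\Q^\chi$, the affine functions are the orthogonal complement of the isotropic
vector $1$. This gives the signature. The function equal to $e_v$ at $v$, to
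$-e_{v'}$ at $v'$ and to $0$ elsewhere is therefore affine, and pairing it with
linear functions shows that its linear part is $v-v'$. This gives \eqref{ortho}
and integrality.
\end{proof}

\subsection{Ages.}
Call $t$ {\em general} if the numbers $t\omega(v)$ are distinct modulo
$\omega(\Gamma)$. For such $t$, the valuation $N_t$ has an orthogonal basis
$b_v(t)$ with values $t\omega(v)$. Put
$$h_v=-\deg S-c_1(v),\qquad f_v(t)=\deg b_v(t)+th_v .$$
By Lemma \ref{flow}, $\deg b_v$ is constant on a small interval to either side of
any given $t$. By Lemma \ref{period}, $f_v$ has period $1$. So far these
functions may depend on $p$.

\begin{Lemma}\label{label}
For each $p$ there is a bijection $v\mapsto x$ onto the fixed points with
$f_v=f_x$ away from jumps. Consequently $h_v=h_x$, and all weights are integers.
\end{Lemma}

\begin{proof}
Choose a small irrational $t_0$ such that the $p^rt_0$ are general and dense
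modulo a common period of all the functions. The bases $b_v(p^rt_0)$ are matched
from each $r$ to the next, with exponents $pf_v(p^rt_0)-f_v(p^{r+1}t_0)$. Fix
$R$. For $r\le R$ the matching survives a small change of the initial values
$t_0\omega(v)$. So for $\bar k$ near $t_0\xi/p$ we have two systems of matched
bases for the valuations $\Phi^r(\nu_{pk}(a_k^p\,\cdot))$, the second being given
by the orbits.

Let $T_r$ be the leading part of the transition matrix between the two systems at
step $r$. Twist its entries by Frobenius, and multiply each by a nonzero constant
and by $u$ to the difference of the two exponents. This gives the leading
transition matrix of the lifted bases, which is polynomial in $u$ and reduces to
$T_{r+1}$. Hence an entry of $T_{r+1}$ is nonzero only if that of $T_r$ is
nonzero and the two exponents agree. A nonzero term of $\det T_R$ therefore gives
a bijection preserving the exponents for all $r<R$.

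One bijection works for infinitely many $R$. For it, the bounded sequence
$(f_v-f_x)(p^rt_0)$ is multiplied by $p$ at each step, and so vanishes. This
proves $f_v=f_x$. Thus $f_x$ has period $1$, and its Fourier expansion shows
that $w_x$ and $w'_x$ are integers.
\end{proof}

Letting $t\to0$, we see that the index of $x$ is the degree of the corresponding
$\alpha_i$. So $x_0$ and $x_\infty$ are the only points of their indices, and
they correspond to the points $v$ where $\omega$ is smallest and largest. We call
these two the {\em extremes} and the others {\em saddles}.

For rational $t$, the {\em class of $v$ at $t$} is the set of $v'$ with
$t(v-v')\in\Gamma$. By Lemma \ref{flow}, each side of $t$ provides a basis of
$W(t,t\omega(v))$ indexed by this class, with degrees $f_{v'}(t\pm)-th_v$. This
has two consequences.
\begin{enumerate}
\item[(a)] The lists $f_{v'}(t+)$ and $f_{v'}(t-)$ over a class agree up to
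order. In particular $f_v$ does not jump at $t$ if $v$ is alone in its class.
\item[(b)] If $W(t,t\omega(v))$ is cyclic, its generator is indexed by the point
of the class with smallest $\omega$ on the side $t+$, and with largest $\omega$
on the side $t-$. This is because multiplication by $H^*(M)$ does not decrease
the nearby valuations.
\end{enumerate}

\subsection{Weights.}
Let $m_{vv'}$ be the largest integer dividing $v-v'$ in $\Gamma$.

\begin{Lemma}\label{weights}
The weights $w_v,w_v'$ of the point corresponding to $v$ are coprime and do not
depend on $p$, and $|e_v|=|w_vw_v'|$. If $v$ has a weight $w\ge2$, there is a
point $v'$ with weight $-w$ such that $\omega(v')>\omega(v)$ and $w$ divides
$v'-v$; symmetrically for weights $-w\le-2$. For each $v$, the greatest common
divisor of the $\chi-2$ by $\chi-2$ determinants of differences of points other
than $v$ is $\prod_{\{v',v''\}\not\ni v}m_{v'v''}$.
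\end{Lemma}

\begin{proof}
Work in characteristic $p$. Suppose that $\pt$ acts nontrivially on some
$W(1/p,\theta)$. Then this module is free, and its degrees range over an interval
of length $2$. Since $0\le f_v\le2$, (b) gives $f_{x_0}(1/p\,+)=0$. This is
impossible because the weights of $x_0$ are coprime. So by \eqref{conn} the
maximal ideal of each local factor of $\mathcal H_p$ has square zero. As the
pairing on $\mathcal H_p$ is nondegenerate, these factors have dimension at most
$2$. Thus at most two points are congruent modulo $p$, and for fixed $v$ the
$m_{vv'}$ are pairwise coprime.

Suppose $p^r$ divides $v'-v$, with $r\geq1$ and $\omega(v')>\omega(v)$. The
corresponding module at $t=p^{-r}$ is cyclic of dimension $2$. By (b), $f_v$
jumps down by $1$ at $t$ and $f_{v'}$ jumps up by $1$. So $p^r$ divides a
positive weight of $v$ and a negative weight of $v'$.

Suppose that $p$ divides both weights of a saddle. They differ in absolute value,
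by our convention. At the reciprocal of the larger one the function jumps, so by
(a) the saddle is congruent to another point modulo $p$. Its function then jumps
at $1/p$, which it does not, since the jumps of the two weights cancel. If $p$
divided both weights of the maximum, there would be a jump by $2$ at $1/p$, which
is also impossible. So the two weights of each fixed point are coprime.

By (a), each weight at $v$ now divides some $m_{vv'}$. Hence $|w_vw'_v|$ divides
$M_v=\prod_{v'}m_{vv'}$, and by the second paragraph the quotient is prime to
$p$. Take the product over $v$. The product of all the weights does not depend on
the bijection, so the total quotient is prime to every $p$. Therefore
$|w_vw'_v|=M_v$. The weights are determined by $M_v$, the index, and
$h_v=h_{x_0}-c_1(v)$, so they do not depend on $p$.

Let $w\ge2$ be a weight of $v$, dividing $m_{vv'}$. By (a), $f_{v'}$ has the
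opposite jump at $1/w$, so $w$ divides a negative weight of $v'$. By symmetry and
coprimality that weight is $-w$. The second paragraph gives
$\omega(v')>\omega(v)$.

It remains to find the determinants and $e_v$. Let $p^r$, with $r\ge1$, be the
exact power of $p$ dividing $v'-v$, and put $B=(v'-v)/p^r$. At $t=p^{-r-1}$ the
two points lie in different summands of $\mathcal T$, whose eigenvalues differ by
$\pm D\cdot B$. So on the two-dimensional module at $p^{-r}$, the class $D$ acts
as $D\cdot B$ times a fixed nonzero operator. By \eqref{conn} the same then holds
at $p^{-r+1},\dots,p^{-1}$, and in the corresponding factor of $\mathcal H_p$.

Thus the coordinates of an affine function in $\mathcal H_p$ are, up to units,
its value on each congruence class and its slope along each such $B$. By
\eqref{trace} the affine functions are the kernel of $\lambda$. Since $\lambda$
is nonzero on every minimal ideal, they map isomorphically to the quotient of
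$\mathcal H_p$ by any minimal ideal. Hence the determinant $I_v$ of the points
other than $v$ has the asserted order at $p$.

So $I_v=M_*/M_v$, where $M_*$ is the product of all the $m_{v'v''}$. On the other
hand, the Gram determinant computed from \eqref{ortho} is
$I_v^2=|\prod e_{v'}|/e_v^2$. Hence $|e_v|=\tau M_v$, where
$\tau^2=|\prod e_{v'}|/M_*^2$. Taking the product over $v$ gives
$\tau^\chi=\tau^2$, so $\tau=1$.
\end{proof}

\section{A generic four-manifold with a pseudo-rotation is toric}

Join $v$ to $v'$ by an {\em edge of weight $w\ge2$} as in Lemma \ref{weights},
and let $C=(v'-v)/w\in\Gamma$ be its class. If the weights at its ends are
$(w,l)$ and $(-w,l')$, then
\begin{equation}\label{edge}
c_1(C)=\frac{h_v-h_{v'}}{w}=2+\frac{l-l'}{w},\qquad C^2=\frac{e_v+e_{v'}}{w^2}.
\end{equation}
In particular $l\equiv l'$ modulo $w$.

\begin{Lemma}\label{sign}
$e_v=w_vw'_v$ for every $v$.
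\end{Lemma}

\begin{proof}
Let $X$ be the set of $v$ with $e_v=-w_vw'_v$. If only one end of an edge were in
$X$, then $C^2\equiv c_1(C)$ modulo $2$ would make $w$ divide $l$ or $l'$, by
\eqref{edge}. So $X$ is a union of components of the graph.

Let $Y$ be any union of components, containing $j$ extremes. We use a form of
Dedekind reciprocity. The function $Q=\sum_Y(f_v-1)^2$ is continuous, since the
two ends of an edge exchange their values at its jumps. We have $Q(0)=j$ and
$Q'=2\sum_Y h_v(f_v-1)$. Integrating, $Q(0)$ exceeds the mean of $Q$ by
$\frac16\sum_Yh_v^2/w_vw'_v$. As the weights are coprime, the mean is
$\frac16\sum_Y(1+1/w_vw'_v)$. Hence
$$\sum_Y\frac{h_v^2+1}{w_vw'_v}=6j-|Y| .$$
For the whole graph this is $12-\chi=c_1^2$, which by Lemma \ref{points} is also
$\sum(h_v^2+1)/e_v$. So the sum over $X$ vanishes, and $|X|=6j$ for $Y=X$. But
exactly two of the $e_v$ are positive, so $X$ contains as many saddles as
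extremes, and $|X|=2j$. Thus $X$ is empty.
\end{proof}

\begin{Lemma}\label{polygon}
There is a toric symplectic four-manifold $M'$ and an isometry
$\Gamma\to H_2(M';\Z)$ preserving $c_1$ and the symplectic class.
\end{Lemma}

\begin{proof}
We count chains as in \cite{Ka}. A {\em chain} is a component of the graph with
the two extremes removed; it may be a single saddle, or a single edge joining the
extremes. Let $w_1,\dots,w_m$ be the absolute values of the weights along it, in
order of increasing $\omega$. It is attached to the minimum exactly if $w_1>1$,
and to the maximum exactly if $w_m>1$. Since $w_i$ divides $w_{i-1}+w_{i+1}$, the
sum $\sigma=\sum1/w_iw_{i+1}$ is a multiple of $1/w_1w_m$, and it is positive
unless $m=1$. By Lemmas \ref{points} and \ref{sign}, the numbers $\sigma$ add up
to $d_0+d_\infty$, where $d_0,d_\infty$ are the values of $1/e_v$ at the
extremes.

An unattached chain has $\sigma\ge1$. A chain attached only to the minimum has
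$\sigma\ge d_0$, strictly if the minimum has two chains attached, and similarly
for the maximum. Suppose there are at least three chains. In each of the
following cases the sum is too large.
\begin{itemize}
\item All chains are attached. Then one is attached only to the minimum, one only
to the maximum, and a third makes one of these inequalities strict.
\item There is an unattached chain, and both extremes have chains attached. Then
$d_0+d_\infty\le1$. In the case of equality each extreme has only one chain
attached, so a further chain has $\sigma>0$.
\item There is an unattached chain, and one extreme, say the minimum, has nothing
attached. Then two other chains each have $\sigma\ge d_\infty$.
\end{itemize}

So there are at most two chains. Extend each to a path from the minimum to the
maximum by edges of weight $1$. If there is only one, add an edge of weight $1$
joining the extremes. We get a cycle through all the points, whose edges have
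classes $C_1,\dots,C_\chi$ of positive area, and whose weights at each $v$ are
$w_v,w'_v$. By \eqref{ortho}, \eqref{edge} and Lemma \ref{sign}, adjacent classes
have product $1$, other distinct classes are orthogonal, and
$c_1(C_i)=C_i^2+2$. By the last statement of Lemma \ref{weights}, the classes
other than any two adjacent ones form a basis of $\Gamma$.

Embed $\Gamma$ in $\Z^\chi$ by intersecting with the $C_i$, and let $n_i$ be the
images of the standard basis vectors in the quotient. Any two consecutive $n_i$
form a basis of this quotient, and $n_{i-1}+C_i^2n_i+n_{i+1}=0$. Since the cycle
closes up, there is a linear form whose value on $n_i$ is the weight of $C_i$ on
one path and minus that weight on the other. It changes sign twice, so the $n_i$
wind once around the origin. They therefore define a smooth toric surface, whose
boundary curves correspond to the $C_i$. The class $[\omega]$ is positive on all
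of these curves, and so is a toric K\"ahler class.
\end{proof}

\begin{Theorem}\label{main}
Let $(M,\omega)$ be a closed simply connected symplectic four-manifold with
generic class. Then $M$ has a pseudo-rotation if and only if it is toric. If $M$
is rational and not toric, every strongly nondegenerate Hamiltonian
diffeomorphism of $M$ has infinitely many periodic points.
\end{Theorem}

\begin{proof}
A generic element of a toric action is a pseudo-rotation. Conversely, suppose $M$
has one. By \cite{BSWX}, for every compatible $J$ there is a $J$-sphere through
every point. So $M$ is rational or ruled \cite{McD1}, and being simply connected
it is rational. Rational surfaces with $b_2\le4$ are toric \cite{KKP}, so we may
assume that Lemma \ref{polygon} applies. It remains to see that $M$ is
symplectomorphic to $M'$.

On $M'$, and hence on $M$, we have $c_1\cdot[\omega]>0$. Let $E$ be any class
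with $E^2=-1$, $c_1(E)=1$ and $\omega(E)>0$. The class $-c_1-E$ has negative
area. So by wall-crossing and Taubes's theorem \cite{Ta,LL}, $E$ is represented
by a $J$-curve for generic $J$. Some component of this curve meets $E$
negatively, and is therefore an exceptional sphere, of area at most $\omega(E)$.
Thus the class of least area among all such $E$ is exceptional, both in $M$ and
in $M'$.

Blow it down in both manifolds. This keeps $c_1\cdot[\omega]$ positive, so we can
repeat until $b_2=2$. There the manifolds are symplectomorphic by \cite{LM}. By
the uniqueness of blow-ups of given sizes \cite{McD2}, so are $M$ and $M'$.

For the last statement we use the theorem of \cite{AL}: on a closed semipositive
manifold with semisimple quantum homology, a Hamiltonian diffeomorphism with more
contractible fixed points, counted homologically, than the sum of the Betti
numbers has infinitely many periodic points. It applies by Lemma \ref{qh}. So a
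strongly nondegenerate Hamiltonian diffeomorphism with finitely many periodic
points is a pseudo-rotation.
\end{proof}

\begin{thebibliography}{BSWX}\small
\bibitem[AK]{AK} D. Anosov and A. Katok, New examples in smooth ergodic theory.
Ergodic diffeomorphisms, {\em Trudy Moskov. Mat. Obshch.} 23 (1970).
\bibitem[AL]{AL} M. Atallah and H. Lou, On the Hofer--Zehnder conjecture for
semipositive symplectic manifolds, {\em J. Mod. Dyn.} 21 (2025).
\bibitem[Ba]{Ba} A. Bayer, Semisimple quantum cohomology and blowups,
{\em IMRN} (2004).
\bibitem[BSWX]{BSWX} S. Bai, E. Shelukhin, N. Wilkins and G. Xu, Quantum Steenrod
powers and Hamiltonian maps, arXiv:2607.25960.
\bibitem[CGG1]{CGG1} E. \c Cineli, V. Ginzburg and B. G\"urel, Pseudo-rotations
and holomorphic curves, {\em Selecta Math.} 26 (2020).
\bibitem[CGG2]{CGG2} E. \c Cineli, V. Ginzburg and B. G\"urel, From
pseudo-rotations to holomorphic curves via quantum Steenrod squares,
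{\em IMRN} (2022).
\bibitem[EP]{EP} M. Entov and L. Polterovich, Calabi quasimorphism and quantum
homology, {\em IMRN} (2003).
\bibitem[GG1]{GG1} V. Ginzburg and B. G\"urel, Conley conjecture revisited,
{\em IMRN} (2019).
\bibitem[GG2]{GG2} V. Ginzburg and B. G\"urel, Hamiltonian pseudo-rotations of
projective spaces, {\em Invent. Math.} 214 (2018).
\bibitem[GP]{GP} L. G\"ottsche and R. Pandharipande, The quantum cohomology of
blow-ups of ${\bf P}^2$ and enumerative geometry, {\em J. Diff. Geom.} 48 (1998).
\bibitem[HK]{HK} J.-C. Hausmann and A. Knutson, A limit of toric symplectic forms
that has no periodic Hamiltonians, arXiv:math/9810122.
\bibitem[Ka]{Ka} Y. Karshon, Periodic Hamiltonian flows on four dimensional
manifolds, {\em Mem. AMS} 141 (1999).
\bibitem[KK]{KK} Y. Karshon and L. Kessler, Distinguishing symplectic blowups of
the complex projective plane, {\em J. Symplectic Geom.} 15 (2017).
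\bibitem[KKP]{KKP} Y. Karshon, L. Kessler and M. Pinsonnault, Counting toric
actions on symplectic four-manifolds, {\em C. R. Math. Acad. Sci. Soc. R. Can.}
37 (2015).
\bibitem[LL]{LL} T.-J. Li and A.-K. Liu, Uniqueness of symplectic canonical
class, surface cone and symplectic cone of 4-manifolds with $b^+=1$,
{\em J. Diff. Geom.} 58 (2001).
\bibitem[LM]{LM} F. Lalonde and D. McDuff, The classification of ruled symplectic
4-manifolds, {\em Math. Res. Lett.} 3 (1996).
\bibitem[LRS]{LRS} F. Le Roux and S. Seyfaddini, The Anosov--Katok method and
pseudo-rotations in symplectic dynamics, {\em J. Fixed Point Theory Appl.} 24
(2022).
\bibitem[LSZ]{LSZ} G. Lan, M. Sheng and K. Zuo, Semistable Higgs bundles,
periodic Higgs bundles and representations of algebraic fundamental groups,
{\em J. Eur. Math. Soc.} 21 (2019).
\bibitem[McD1]{McD1} D. McDuff, Immersed spheres in symplectic 4-manifolds,
{\em Ann. Inst. Fourier} 42 (1992).
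\bibitem[McD2]{McD2} D. McDuff, From symplectic deformation to isotopy, in
{\em Topics in Symplectic 4-Manifolds}, International Press (1998).
\bibitem[MS]{MS} D. McDuff and D. Salamon, {\em $J$-holomorphic Curves and
Symplectic Topology}, AMS (2012).
\bibitem[Se]{Se} P. Seidel, The equivariant pair-of-pants product in fixed point
Floer cohomology, {\em GAFA} 25 (2015).
\bibitem[Sh1]{Sh1} E. Shelukhin, On the Hofer--Zehnder conjecture,
{\em Ann. of Math.} 195 (2022).
\bibitem[Sh2]{Sh2} E. Shelukhin, Pseudo-rotations and Steenrod squares revisited,
arXiv:1909.12315.
\bibitem[SW]{SW} P. Seidel and N. Wilkins, Covariant constancy of quantum
Steenrod operations, {\em J. Fixed Point Theory Appl.} 24 (2022).
\bibitem[SZ]{SZ} E. Shelukhin and J. Zhao, The $\Z/(p)$-equivariant
product-isomorphism in fixed point Floer cohomology, {\em J. Symplectic Geom.} 19
(2021).
\bibitem[Ta]{Ta} C. Taubes, ${\rm SW}\Rightarrow{\rm Gr}$: from the
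Seiberg--Witten equations to pseudo-holomorphic curves, {\em J. Amer. Math. Soc.}
9 (1996).
\end{thebibliography}

\end{document}
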